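\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Err}{\mathrm{Err}}

\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\title{Motion by mean curvature\\ for the Widom--Rowlinson fluid\\ at fixed activity}
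\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\footnotesize
\noindent\textsc{Abstract.} We consider the birth-and-death dynamics of the continuum Widom--Rowlinson model in dimension $d\ge3$, at a large but fixed activity. We prove that, for well-prepared initial laws and under diffusive scaling, the boundary between the two phases moves by mean curvature as long as this motion is smooth. The velocity is $\mu\sigma H$, where $\sigma$ is the equilibrium surface tension and $\mu>0$ is a Green--Kubo mobility. No parameter of the model is rescaled, so thermal fluctuations remain of order one, both at the interface and in the bulk.
\end{quote}

\section{Introduction}

A phase boundary in a system without conservation laws is expected to move by mean curvature. We derive this law for a particle system with finite range interactions, keeping the temperature and the range fixed.

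\paragraph{The dynamical Widom--Rowlinson model.} A configuration $\om=(\om^r,\om^b)$ consists of red and blue particles in $\R^d$. It is \emph{admissible} if no red particle is within distance $1$ of a blue one. Let $\pi=\pi_L$ be the law of two independent Poisson processes of intensity $z$, the red one in $(-L,L)^d$ and the blue one in $(-2L,2L)^d$, conditioned to be admissible \cite{wr}. In the associated Glauber dynamics every particle dies at rate $1$, and particles of each colour are born with intensity $z$ wherever this is allowed. For large $z$ there are a red phase and a blue phase \cite{ruelle,cck}. In each of them, we write $\rho_+$ for the density of the majority colour and $\rho_-$ for that of the minority colour.

\paragraph{Microscopic derivations of motion by curvature.} The curvature law goes back to Lifshitz \cite{lifshitz} and to Allen and Cahn \cite{ac}. Spohn \cite{spohn} formulated it as a hydrodynamic limit for Glauber dynamics and predicted a Green--Kubo formula for the mobility. The existing proofs cover three situations.

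In the first, an additional limit suppresses the fluctuations and reduces the problem to a reaction-diffusion equation. This is the case for Kac potentials of diverging range \cite{dopt,ks95,ks97} and for diverging stirring or voting rates \cite{ft,hd}. In the second, the temperature is zero. Lacoin, Simenhaus and Toninelli \cite{lst} treated the planar Ising model in this case; see also \cite{dagallier} for a contour dynamics, and \cite{cmst} for droplet lifetimes in dimension three. In the third, the two phases are replaced by a height function, as in the work of Funaki and Spohn \cite{fs}.

The Widom--Rowlinson dynamics itself has been studied in a mean field scaling \cite{fkko} and in connection with metastability \cite{hjkp}. We know of no earlier derivation of the curvature law for a finite range model with two bulk phases at fixed positive temperature.

\paragraph{Description of the results.} Theorem~\ref{thm:main} gives such a derivation in every dimension $d\ge3$. It rests on Theorem~\ref{thm:class}, which says that there is exactly one equilibrium state of the interface for each normal direction.

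As in the entropy method \cite{gpv}, we study local limits of the process, here as seen from the interface. The probability current has a local limit as well, and this limit solves a linear equation. For Kac potentials, the mobility comes from the one-dimensional kernel of the operator linearized at the standing wave \cite{spohn,ks97}. Here that operator is replaced by the Helffer--Sj\"ostrand operator of the interface state \cite{hs,bcdp}. Its kernel is one-dimensional by a Perron--Frobenius argument, which takes the place of Varadhan's characterization of closed forms \cite{varadhan}. No spectral gap is needed at the interface. A balance of forces, involving the Kirkwood--Buff stress \cite{kb}, then relates the current to the curvature.

We borrow several other tools. Surface tension is handled with thin plates, as in \cite{bodineau,cp}. The limit is identified by the relative energy argument of Hensel and Laux \cite{hl}. The proof of Theorem~\ref{thm:class} combines Sheffield's cluster swapping \cite{sheffield} with the gluing of reflected cutsets used for maximal flows \cite{zhang}.

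\paragraph{Additional comments.} We do not treat flows past singularities, nor initial laws with excess entropy. The dimension $2$ is excluded because a covering sum in Section~\ref{sec:unique} diverges there. Invariance under all rigid motions is used in an essential way, so the proof does not apply to lattice models.

\paragraph{Organization of the article.} Section~\ref{sec:prelim} introduces contours, surface tension and interface measures. In Section~\ref{sec:result} we state the results and reduce the convergence theorem to two propositions. Section~\ref{sec:bulk} controls the bulk and constructs the local limits. Section~\ref{sec:flat} shows that these limits are flat, and Section~\ref{sec:entropy} bounds their entropy. The linear equation is solved in Section~\ref{sec:linear} and the limit equations are derived in Section~\ref{sec:limit}. Section~\ref{sec:unique} proves the uniqueness of the interface state.

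\paragraph{Notation.} Constants $c,C$ may depend on $d$ and $z$. We write $B_r=B(0,r)$, $E^{+r}$ for the $r$-neighbourhood of a set $E$, and $\tau_x\om$ for $\om$ seen from $x$. Points are written $x=(x',x_d)$, and $x_d$ is called the height. We fix a smooth radial probability density $\zeta$ supported in $B_1$ and put $\zeta_r=r^{-d}\zeta(\cdot/r)$. Test functions of $x/L$ have compact support in $\Omega=(-1,1)^d$. Throughout, $d\ge3$, $z\ge z_0(d)$ and $\ell=\log^2L$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The dynamics}

A \emph{site} $y$ is a position together with a colour, and $dy$ includes the sum over colours. An \emph{edge} is a pair $e=(y,\om)$ such that $\om+y$ is admissible. Its endpoints are $e_-=\om$ and $e_+=\om+y$. We set $D_yF(\om)=F(\om+y)-F(\om)$ and
\begin{equation}\label{eq:gnz}
[u]=\pi\Big(z\int u(y,\om)\,dy\Big)=\pi\Big(\sum_{y\in\om}u(y,\om-y)\Big),
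\end{equation}
where the integral is over admissible sites. The second equality is the Georgii--Nguyen--Zessin (GNZ) identity.

For $\nu=f\pi$, let $\cH(\nu)=\pi(f\log f)$, $q=Df$ and $\cD=[(D\sqrt f)^2]$. We write $\cD(B)$ for the contribution of the sites in $B$. If $\nu_t$ is the law of the process at time $L^2t$, then
\begin{equation}\label{eq:dyn}
\frac{d}{dt}\nu_t(F)=-L^2[q_t\,DF],\qquad \cH(\nu_t)+4L^2\int_0^t\cD_s\,ds\le\cH(\nu_0).
\end{equation}
We shall often use the identities
\begin{equation}\label{eq:q}
q=2\sqrt{f(e_\pm)}\,D\sqrt f\mp(D\sqrt f)^2 .
\end{equation}

\subsection{Contours and pure phases}

A \emph{cluster} is a component of the graph joining particles at distance at most $1$. A \emph{$2$-cluster} is a component of the graph joining particles of equal colour at distance at most $2$.

When colours are forgotten, $\pi$ has density proportional to $2^{\cl(\om)}$ with respect to a Poisson process of intensity $z$. Here $\cl$ counts the clusters that are not forced to be blue, and colours are recovered by fair coin tosses \cite{cck}. We call \emph{cluster measure} any law of this form in a bounded region. The count $\cl$ may involve a fixed exterior configuration, some of whose clusters are wired together, and a \emph{forced} region whose particles are all wired together.

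Fix a grid of \emph{cells} of side $1/(4\sqrt d)$. The content of a cell changes $\cl$ by a bounded amount. Hence, under a cluster measure, emptying or filling $m$ given cells costs at most a factor $e^{Cm}$. Moreover, given everything else, a cell is empty with a probability that tends to $0$ as $z\to\infty$.

A \emph{chain} is a set of empty cells connected by steps of length at most $100$, and a \emph{contour} is a maximal chain. Let $N_m$ count the cells in chains of at least $m$ cells that meet a region of volume $v$. Counting lattice animals gives the Peierls bound
\begin{equation}\label{eq:peierls}
E\,e^{N_m}\le\exp(Cve^{-m}).
\end{equation}
It persists if some cells are conditioned to be occupied. We take $z_0$ so large that it also holds for the union of the empty cells of two independent samples, with steps of length $200$.

In $\R^d$, as in a box, each component of the complement of a connected set has a connected boundary. We use this together with two observations.
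\begin{itemize}
\item[(V)] If $x$ is at distance exactly $1/2$ from a union of clusters, then $B(x,1/2)$ contains no particle, and so it contains an empty cell.
\item[(C)] Add to a ball the $50$-neighbourhoods of the contours within distance $50$ of it. If the result is bounded, its outer boundary is connected and at distance at least $50$ from all empty cells. The particles within distance $40$ of this boundary are $1/4$-dense and lie in one cluster. We call them a \emph{collar}.
\end{itemize}

\begin{lem}[Factorization]\label{lem:factor}
Let $\cC\subset A'\subset A$ be finite unions of cells with $\cC^{+20}\subset A'$ and $(A')^{+10}\subset A$. Let $\gamma$ be a cluster measure in a region containing $A^{+2}$, with no forced region there. The probability that the empty cells of $A$ are those of $\cC$, and that the configuration in $A'$ lies in $d\eta$, is
\[
2^{\Delta(\eta)}\,p^{-\#A'}\,\mathrm{Poisson}(d\eta)\;\gamma(A\text{ is occupied}).
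\]
Here $p$ is the Poisson probability that a cell is occupied, and $\Delta(\eta)$ is the decrease of $\cl(\eta)$ when a particle is added to each cell of $\cC$. The same holds in a box with free boundary conditions, all neighbourhoods being intersected with the box.
\end{lem}
\begin{proof}
A path that leaves a component of $\cC^{+10}$ returns through the same boundary component, along which all cells are occupied. The excursion can therefore be replaced by a path in $A'$. So filling $\cC$ decreases $\cl(\om)$ by exactly $\Delta(\eta)$. Once $A$ is occupied, $\cl(\om)$ does not depend on the configuration in $A'$.
\end{proof}

\begin{lem}[Mixing]\label{lem:mix}
Let $W$ be convex. Consider two cluster measures, each conditioned on the occupation of some cells. Assume that in $W^{+r}$ both are defined, have no forced region and carry the same conditioning. Then they can be coupled to agree in $W$ with probability at least $1-C|W^{+1}|e^{-cr}$.
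\end{lem}
\begin{proof}
Take independent samples. Reveal the exterior of $W^{+r}$ and the chains attached to it, made of cells that are empty in either sample. By \eqref{eq:peierls}, these chains stay away from $W$ with the stated probability. The unrevealed region containing $W$ is then bordered by a connected layer occupied in both samples, and the two conditional laws inside coincide.
\end{proof}

The \emph{Dirichlet measure} $\pi_D$ allows red particles in $D$ only, and blue particles everywhere. Its red marginal has birth rate
\[
b(x,\eta)=z\exp\big(-z|B(x,1)\setminus\eta^{+1}|\big),
\]
which increases with $\eta$. So this marginal increases with $D$ and with red boundary conditions \cite{cck,gk}. By (V) and \eqref{eq:peierls}, the diameters of its $2$-clusters have exponential tails. Explore, in the larger of two ordered samples, the $2$-clusters that meet the place where the domains or boundary conditions differ. Outside them the conditional laws coincide. This gives a monotone coupling in which the samples differ only on these $2$-clusters.

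Consequently, if $D$ and $D'$ coincide in $B_r$, then $\pi_D$ and $\pi_{D'}$ are within $Ce^{-cr}$ of each other in $B_{r/2}$. The blue phase $\pi^b=\lim_{D\uparrow\R^d}\pi_D$ exists, is invariant under rigid motions and mixes exponentially. In particular, the particle numbers in a union of $m$ cells deviate from their means by $\eps m$ with probability $O(m^{-p})$ for every $p$. The red phase $\pi^r$ is obtained by exchanging colours. By GNZ, $\rho_+\ge0.9z$ and $\rho_-\le0.1z$.

Lemma~\ref{lem:mix} also applies to arbitrary coloured boundary conditions, in the following way. Reveal the chains attached to the exterior of $W^{+2r}$. If they miss $W^{+r}$, the conditional law in $W$ is within $C|W^{+1}|e^{-cr}$ of $\pi^r$ or $\pi^b$, according to the colour of the enclosing layer.

\subsection{Surface tension}

A \emph{plate} $\Pi$ is a box in any position, made of cells of its own grid, with base of side $M$ and height $\delta M$. Let $\Pi^+$ be the box enlarged by $\delta M$ on every side. We say that $\Pi$ is \emph{cut} if no cluster of $\om\cap\Pi$ joins its bottom and top layers of cells, and no chain of diameter $\sqrt M$ comes within distance $200$ of its bottom or top face. The surface tension is
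\begin{equation}\label{eq:sigma}
\sigma=\liminf_{\delta\to0}\liminf_{M\to\infty}\ -M^{1-d}\log\pi^b(\Pi\text{ is cut}).
\end{equation}
Emptying a layer shows that $\sigma<\infty$, while (V) and \eqref{eq:peierls} give $\sigma>0$.

\begin{lem}\label{lem:plate}
For large $M$, every cluster measure $\gamma$ in $\Pi^+$ without forced region satisfies
\[
|\log\gamma(\Pi\text{ is cut})-\log\pi^b(\Pi\text{ is cut})|\le C\delta M^{d-1}.
\]
\end{lem}
\begin{proof}
Filling a layer of thickness $200$ outside the lateral faces preserves the event and costs $e^{C\delta M^{d-1}}$. After this, the contours near $\Pi$ stay within $2\sqrt M$ of it. Apply Lemma~\ref{lem:factor} to these contours, with $\Pi\subset A'$. Adding the cells of $A$ one at a time, Lemma~\ref{lem:mix} shows that the two probabilities that $A$ is occupied have ratio $1+o(1)$.
\end{proof}

\subsection{Phases and defects}

In the finite system, a set is \emph{big} if its diameter exceeds $\ell$, and $\Gamma$ is the union of the contours of diameter at least $\ell/1000$ that meet $(-L,L)^d$. In infinite volume, big means unbounded and $\Gamma$ is the union of the infinite contours. The entropy inequality and \eqref{eq:peierls} give
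\begin{equation}\label{eq:area}
\nu(|\Gamma|)\le\cH(\nu)+o(1),
\end{equation}
and the same holds for any other threshold $c\ell$.

Let $\cR$ and $\cB$ be the unions of the big red and the big blue $2$-clusters. Let $U_b$ be the union of the big components of the open $20$-neighbourhood of $\{\dist(\cdot,\cR)\ge1/2\}$. Define $U_r$ in the same way from $\cB$, and note that $\cR^{+20}\subset U_r$. The phase indicator and the interfacial region are
\[
\chi=1-\un_{U_b},\qquad I=\{\un_{U_b}+\un_{U_r}\ne1\}.
\]
Both $\partial U_b$ and $\partial U_r$ lie in the closure of $I$. We set $Y_r(\om)=1$ if $\om\setminus B_r$ has big $2$-clusters of both colours meeting $B_{r+2}$, and $Y_r(\om)=0$ otherwise.

The \emph{defect radius} $\fd(x)$ is the largest integer $m$, at most $10\ell$ in the finite system, such that $B(x,m)$ contains one of the following objects with diameter at least $m/100$:
\begin{itemize}
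\item a connected part of a $2$-cluster that is not big;
\item a chain at distance more than $5$ from $\cR$, or at distance more than $5$ from $\cB$.
\end{itemize}
By convention $\fd\ge10^5$.

\begin{lem}\label{lem:geom}
\textup{(a)} The sets $\partial U_b$ and $\partial U_r$ are within distance $C$ of $\Gamma$. If $\cR$ and $\cB$ both meet $B(x,r)$, with $r\le\ell/10$, then $\Gamma$ meets $B(x,r+C)$.

\textup{(b)} On $\{\fd(x)\le m\}$, where $m\le\ell/100$, the traces of $\cR,\cB,U_b,U_r$ on $B(x,m)$ are determined by $\om\cap B(x,4m)$.

\textup{(c)} If moreover $x\in I$, then $\cR$ and $\cB$ both meet $B(x,10m)$.
\end{lem}
\begin{proof}
(a) Otherwise there is a collar that is not big. Big $2$-clusters of both colours cannot cross it. If $\cR$ crosses it, then $U_b$ cannot.

(b) A $2$-cluster that meets $B(x,2m)$ is either big or of diameter less than $m/10$. The same holds for the components in the definition of $U_b$. Indeed, by (V), the outer boundary of a component that is not big is followed by a chain. This chain is far from $\cB$, because $\cB$ lies in the big components.

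(c) Suppose that $\cB$ misses $B(x,10m)$. Then all chains in $B(x,9m)$ have diameter less than $m/10$, so $B(x,m)$ is enclosed by a nearby collar. This collar is too long not to belong to a big $2$-cluster, so it lies in $\cR$. Hence $x\notin U_b$ and $x\in U_r$.
\end{proof}

\subsection{Interface measures and forms}

\begin{defi}
An \emph{interface measure} is a $\sigma$-finite, translation invariant measure $Q$ on admissible configurations in $\R^d$ which satisfies the DLR equations, is carried by $\bigcup_r\{Y_r=1\}$, and has $Q(Y_r)\le Cr^C$.
\end{defi}

A \emph{form} is a translation covariant function $u(y,\om)=u_y(\om)$ of edges. We put $\langle u,v\rangle_Q=z\sum_yQ(u_yv_y;\ y\text{ admissible})$, where $y$ runs over the two sites at the origin. A form is \emph{closed} if $D_xu_y=D_yu_x$ whenever $\om+x+y$ is admissible. An observable $F$ defines the closed form
\[
\sd F(y,\om)=\int D_y(F\circ\tau_x)(\om)\,dx .
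\]
We regard $\chi$ as the observable $\chi(0)$.

The class $\cA$ of \emph{correctors} consists of the bounded measurable functions $G$ with the following property for some $r$. The function $G$ vanishes when $Y_r=0$, and it depends only on $\om\cap B_{r+2}$ and on which particles in $B_{r+2}\setminus B_r$ belong to big $2$-clusters of $\om\setminus B_r$.

\section{The convergence result}\label{sec:result}

\subsection{Statement of the main results}

We say that laws $\nu=\nu^L$ \emph{have profile} $K$ if $L^{-d}\sum_{x\in\om^r}\delta_{x/L}$ converges weakly, in probability, to $(\rho_-+(\rho_+-\rho_-)\un_K)\,dx$ on $\Omega$.

\begin{thm}[Convergence]\label{thm:main}
Let $d\ge3$ and $z\ge z_0(d)$. Let $\sigma$ be given by \eqref{eq:sigma} and $\mu$ by \eqref{eq:mu} below. Then $0<\mu<\infty$.

Let $(K_t)_{0\le t\le T}$ be a smooth family of open sets, compactly contained in $\Omega$, whose boundaries move inward with normal velocity $\mu\sigma H$, where $H$ is the sum of the principal curvatures. Assume that the initial laws $\nu_0$ have profile $K_0$ and satisfy
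\begin{equation}\label{eq:prepared}
\limsup_{L\to\infty}L^{1-d}\cH(\nu_0)\le\sigma\Per(K_0).
\end{equation}
Then, for every $t\le T$, the laws of the process at time $L^2t$ have profile $K_t$.
\end{thm}

For instance, a ball of radius $aL$ has radius $L\sqrt{a^2-2(d-1)\mu\sigma t}$ at time $L^2t$, to leading order.

\begin{thm}[Interface states]\label{thm:class}
For each unit vector $n$ there is exactly one ergodic interface measure $Q_n$ with $Q_n(\nabla(\zeta*\chi)(0))=-n$. Every interface measure has the form $\int Q_n\,V(dn)$ for a finite measure $V$.
\end{thm}

Let $Q^\circ$ be the average of $Q_n$ over the unit sphere. The mobility is given by the Green--Kubo formula in variational form,
\begin{equation}\label{eq:mu}
\mu=\inf_{G\in\cA}\|\sd\chi+\sd G\|^2_{Q^\circ}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

The first proposition below shows that the hypotheses on $\nu_0$ can be met. The second says that the averaged interface is a weak solution of the flow. They are proved in Sections~\ref{sec:entropy} and~\ref{sec:limit}.

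\begin{prop}[Initial laws]\label{prop:initial}
For every smooth $K\Subset\Omega$ there are $\eps_L\to0$ such that
\[
\pi\big(\|\chi(L\,\cdot)-\un_K\|_{L^1(\Omega)}\le\eps_L\big)\ge\exp\big(-(\sigma\Per K+o(1))L^{d-1}\big).
\]
Conditioning $\pi$ on this event gives laws with profile $K$ that satisfy \eqref{eq:prepared}.
\end{prop}

\begin{prop}[Limit equations]\label{prop:weak}
We have $0<\mu<\infty$. Under \eqref{eq:prepared}, along a subsequence of any given sequence, $\nu_t(\chi(L\,\cdot))$ converges weakly for every $t$ to a function $\bar\chi_t$, which is weakly continuous in $t$. There are measures $V_t(dx,dn)$ on $\Omega\times\mathbb S^{d-1}$ and a function $\lambda\in L^2(V_t\,dt)$ such that, for a.e.\ $t$ and all test fields $X$,
\begin{gather}
\int\bar\chi_t\dv X=\int X\cdot n\,dV_t,\label{eq:w1}\\
\sigma|V_t|+\mu\int_0^t\!\!\int\lambda^2\,dV_s\,ds\le\sigma\Per K_0,\label{eq:w2}\\
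\sigma\int(\mathrm{Id}-n\otimes n):\nabla X\,dV_t=\int\lambda\,X\cdot n\,dV_t,\label{eq:w3}
\end{gather}
and $\partial_t\bar\chi=-\mu\int\lambda\,V_t(\cdot,dn)$ in the sense of distributions.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lln} below, having profile $K$ is equivalent to the convergence of $\chi(L\,\cdot)$ to $\un_K$. Since $\chi\in\{0,1\}$, it is enough to show that $\bar\chi_t=\un_{K_t}$, knowing that this holds at $t=0$. We follow \cite{hl}. Rescale time so that $\mu\sigma=1$, and put $h=\lambda/\sigma$.

Let $g$ be the signed distance to $\partial K_t$, positive outside. Let $\xi=\nabla(\Phi\circ g)$, where $\Phi'$ is supported near $0$, equals $1-g^2$ for small $g$, and lies in $[0,1)$ for $g\neq0$. Let $\beta$ be a smooth compactly supported field equal to $-\partial_tg\,\nabla g$ near the support of $\xi$. Then
\[
\partial_t\xi+(\beta\cdot\nabla)\xi+(\nabla\beta)^T\xi=0,\qquad(\xi\cdot\nabla)\beta=0,\qquad\dv\xi+\beta\cdot\xi=O(|g|).
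\]
By \eqref{eq:w1}, $E(t)=|V_t|-\int\bar\chi_t\dv\xi$ equals $\int(1-\xi\cdot n)\,dV_t$. It therefore controls the integrals of $|n-\xi|^2$ and $g^2$. From \eqref{eq:w2} and the equation for $\bar\chi$,
\[
E(t)\le\int_0^t\!\!\int\big(-h^2+h\dv\xi-n\cdot\partial_t\xi\big)\,dV_s\,ds .
\]
Add \eqref{eq:w3} with $X=\beta$, and \eqref{eq:w1} with the divergence free field $(\xi\cdot\nabla)\beta+\beta\dv\xi-(\beta\cdot\nabla)\xi-\xi\dv\beta$. The integrand becomes
\[
-(h-\dv\xi)(h+\beta\cdot n)+(1-\xi\cdot n)\dv\beta-(n-\xi)\cdot\big((n-\xi)\cdot\nabla\big)\beta .
\]
Its first term is at most $\frac14(\dv\xi+\beta\cdot n)^2\le C(g^2+|n-\xi|^2)$. Hence $E(t)\le C\int_0^tE$, and $E=0$. So $V_t$ is carried by $\partial K_t$, and $\bar\chi$ is locally constant in space-time off the moving surface. Thus $\bar\chi_t=\un_{K_t}$.
\end{proof}

\section{Relaxation in the bulk and local limits}\label{sec:bulk}

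\subsection{Poincar\'e inequalities}

\begin{lem}\label{lem:crude}
Condition a Poisson process of total intensity $\Lambda$ on a class of configurations that is stable under deletions. Then $\operatorname{Var}F\le e^\Lambda[(DF)^2]$. For every bounded centred $Z$ there is a function $j$ of edges, with $|j|\le e^\Lambda\|Z\|_\infty$, such that $E(ZF)=[j\,DF]$ for all $F$.
\end{lem}
\begin{proof}
Expand $F(\om)-F(\emptyset)$ by deleting the particles in uniformly random order. An edge $(y,\eta)$ with $|\eta|=n$ is used by a configuration with $k$ further particles with probability $k!\,n!/(n+k+1)!$. This is at most the inverse of the length of the path. Summing over the further particles gives $\sum_k\Lambda^k/k!$.
\end{proof}

\begin{lem}\label{lem:gap}
Restrict red particles to $D\subset B_r$, and blue particles to a bounded set containing $D^{+1}$. Then $\operatorname{Var}F\le C\exp(r^{1/3})[(DF)^2]$.
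\end{lem}
\begin{proof}
Given either colour, the other is Poisson and has Poincar\'e constant $1$. Let $\bar F=E(F|\om^r)$. Then $D_x\bar F$ is the conditional mean of $F(\om^r+x,\om^b\setminus B(x,1))-F(\om)$, so $[(D\bar F)^2]\le C[(DF)^2]$ by the proof of Lemma~\ref{lem:crude}. We may therefore assume that $F$ depends on $\eta=\om^r$ only, and that $r$ is large. Let $P_t=e^{t\mathcal L}$ be the monotone dynamics in $D$ with birth rate $b$ and death rate $1$.

\medskip\noindent\textbf{Step 1: block updates.}
Take $d+1$ grids of side $\varrho=r^{1/(4d)}$, shifted along the diagonal by multiples of $\varrho/(d+1)$. No point is within $c\varrho$ of the faces of all of them. Let $K_j$ resample $\eta$ at distance more than $1$ from the faces of the $j$th grid, and let $K=K_0\cdots K_d$. With $N$ the number of particles, put
\[
g(\eta)=\min\{1,\ KN(\eta)-KN(\emptyset)\}.
\]
This function is increasing, and it bounds the total variation distance between $K(\eta,\cdot)$ and $K(\emptyset,\cdot)$.

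Let $\eta$ be the red part of $\pi^b$ in $D$, and couple the two sequences of updates monotonically. Both stay dominated by $\pi^b$. After the $j$th update, discrepancies lie in $2$-clusters attached to earlier discrepancies near the faces of the $j$th grid. None survive unless some $2$-cluster has diameter at least $c\varrho$. Hence $\pi^b(g)\to0$ as $r\to\infty$.

\medskip\noindent\textbf{Step 2: a moving supersolution.}
Put $a=r^{d+1}$. Let $m_0$ be the red marginal when red particles are restricted to $B_{10a}$ and blue particles are forbidden in $B_{r+1}$. Let $m_s$ be its translate by $se_1$, for $0\le s\le a$. In $D$, its birth rate $b_s$ satisfies $b_s(x,\eta)\ge b(x,\eta\cap D)$ and $|\nabla b_s|\le Cb_s$. For bounded functions $G$ of $\eta\cap D$, GNZ and an integration by parts give
\[
\frac d{ds}m_s(G)=-m_s\Big(\int_D\partial_1b_s\,D_xG\,dx\Big).
\]
(Check this for smooth local $G$, and extend its integrated form by a monotone class argument.)

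If $G$ is increasing, then $m_s(\mathcal LG)=m_s\int_D(b-b_s)D_xG\le0$. Apply this to $G=g_t^2$, where $g_t=P_{T-t}g$, and take $s=at/T$. We obtain
\[
\frac d{dt}m_s(g_t^2)\ge m_s\int_Db_s\Big((D_xg_t)^2-\frac{Ca}T|D_xg_t|\Big)dx\ge-\frac{Ca^2r^d}{T^2}.
\]
So $m_0((P_Tg)^2)\le m_a(g)+o(1)$ for $T=r^{3d+3}$.

Forbidding blue particles in a ball of radius $r+1$ costs at most $e^{Cr^d}$. Hence, under $m_a$, the $2$-clusters meeting $B(ae_1,r+2)$ reach $D$ with probability at most $e^{Cr^d-ca}$. Given these $2$-clusters, the rest is dominated by $\pi^b$. Thus $m_a(g)\to0$ and $m_0(P_Tg)\le1/4$.

\medskip\noindent\textbf{Step 3: conclusion.}
Let $K_*$ sample blue given red, and then red given blue. Its output is dominated by a Poisson process in $D$, which is the restriction of $m_0$. So every row of $\mathcal K=K_*P_TK$ is within $1/4$ of $K(\emptyset,\cdot)$. The self-adjoint operator $\mathcal K\mathcal K^*$ halves oscillations, so $\|\mathcal KF\|_2\le2^{-1/2}\|F\|_2$ for centred $F$.

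On the other hand, $\|F-\mathcal KF\|_2$ is at most the sum of the corresponding norms for the factors of $\mathcal K$. By Lemma~\ref{lem:crude} and tensorization, this sum is at most $(1+\sqrt T+e^{C\varrho^d})[(DF)^2]^{1/2}$.
\end{proof}

For a ball $B$, let $\cG^b_B$ be generated by the red $2$-clusters not contained in $B$, which we call \emph{frozen}, and by the blue particles outside $B^{+1}$. These $\sigma$-fields decrease with $B$. The conditional law given $\cG^b_B$ is a Dirichlet measure, except that blue particles within distance $1$ of the frozen ones are removed. Lemma~\ref{lem:gap} applies to it. We define $\cG^r_B$ by exchanging colours.

Let $\cG$ be such a $\sigma$-field, or the $\sigma$-field of the exterior of $B$, and let $C_\cG$ be the Poincar\'e constant. Then $\|\sqrt f-\sqrt{\pi(f|\cG)}\|_2^2\le2C_\cG\cD(B^{+1})$. With $\tilde\nu=\pi(f|\cG)\pi$, it follows that for $|Z|\le1$,
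\begin{equation}\label{eq:hell}
|\nu(Z)-\tilde\nu(Z)|\le C\sqrt{C_\cG\cD(B^{+1})\min\{\nu(Z^2),\tilde\nu(Z^2)\}}+CC_\cG\cD(B^{+1}).
\end{equation}

\subsection{Defects and densities}

In this subsection $\cH(\nu)\le CL^{d-1}$, and $x/L$ ranges over a compact subset of $\Omega$. We write $\Err=L^{o(1)}\cD+L^{-1}$.

\begin{lem}\label{lem:defect}
For $1\le r\le c\ell$,
\[
\int\nu\big(\fd(x)\ge k,\ \dist(x,\Gamma)\le r+C\fd(x)\big)\,dx\le Cr^de^{-ck}L^{d-1}+\Err,
\]
and $\int\nu(\fd(x)\ge c\ell)\,dx\le\Err$. For an interface measure,
\[
Q(\fd(0)\ge k,\ Y_r=1)\le C(r+k)^Ce^{-ck}.
\]
These bounds persist if $\fd$ is computed after erasing the particles in a ball of fixed radius around the point. The first two also hold with $\fd(x)$ replaced by the number of particles in $B(x,2)$, capped at $\ell$.
\end{lem}
\begin{proof}
Let $\fd(x)=m$. Suppose first that a red $2$-cluster that is not big meets $B(x,m+5)$ and has diameter $m'\ge m/100$. Given $\cG^b_B$ with $B=B(x,2m+2m')$, this has probability at most $Ce^{-cm'}$. Blue $2$-clusters are treated in the same way.

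If there is no such $2$-cluster, there is a chain of diameter $m/100$ that stays away from, say, $\cR$. It then stays away from all the frozen particles of $\cG^b_{B(x,3m)}$. By \eqref{eq:peierls}, this has conditional probability at most $Ce^{-cm}$.

If $B$ has radius less than $c\ell$, replace the condition on $\Gamma$ by the weaker condition that a chain of diameter $c\ell$, lying outside $B^{+1}$, comes near $B$. This event is measurable for the conditioning, and its volume is controlled by \eqref{eq:area}. For larger balls drop the condition, since $e^{-c\ell}$ decays faster than any power of $L$. Now apply \eqref{eq:hell}, with $C_\cG=L^{o(1)}$, and sum over $m$ and $m'$.

For $Q$, use the DLR equations and localize with $Y_{r+Cm+Cm'}$. The last assertions follow by conditioning on the exterior of a fixed ball. That ball is empty with conditional probability bounded below, and its particle number has Poisson tails.
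\end{proof}

\begin{lem}\label{lem:lln}
Let $r=L^{1/(4d)}$ and $u=\zeta_r*\om^r$. For each $\eps>0$, the set of $x$ such that $|u-\rho_--(\rho_+-\rho_-)\chi|>\eps$ somewhere in $B(x,2r)$ has mean volume $O(L^{d-1/4})$. Moreover, $u(L\,\cdot)$ is uniformly integrable.
\end{lem}
\begin{proof}
By \eqref{eq:area}, the points within $10r$ of $\Gamma$ have mean volume $O(r^dL^{d-1})$. If $\Gamma$ misses $B(x,10r)$, then $\chi$ is constant in $B(x,2r)$ and records the colour of the enclosing collar. So, under $\pi$ and given the exterior of $B(x,10r)$, the probability that $\Gamma$ misses this ball and the inequality holds is $O(r^{-d})$, by Lemma~\ref{lem:mix}. Apply the entropy inequality to the number of such events in a family of disjoint balls. The last claim follows from the entropy inequality and Poisson domination.
\end{proof}

\subsection{Local limits}

Let $(\nu_t)_{t\le T}$ be any family of laws, possibly constant in $t$, such that
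\begin{equation}\label{eq:slow}
\sup_t\cH(\nu_t)\le CL^{d-1},\qquad\int_0^T\cD_t\,dt\le CL^{d-9/4}.
\end{equation}

\begin{lem}\label{lem:limit}
Along a subsequence, there is a measure $\bQ(dt,dx,d\om)$, whose disintegrations over $(t,x)$ are interface measures, such that
\begin{equation}\label{eq:limF}
L^{1-d}\iint\varphi(t,x/L)\,\nu_t(F\circ\tau_x)\,dx\,dt\to\bQ(\varphi F)
\end{equation}
for $F=gY_r$ with $g$ bounded and local. If $\int\cD_t\,dt\le CL^{d-3}$, there is also a closed form $\psi\in L^2(\bQ)$ such that
\begin{equation}\label{eq:limq}
L^{2-d}\int[q_t\,\varphi(t,y/L)\,u]\,dt\to\langle\psi,\varphi u\rangle_\bQ
\end{equation}
for forms $u$ of the same type, and
\begin{equation}\label{eq:fisher}
\|\psi\un_{t\le t_0}\|_\bQ^2\le\liminf4L^{3-d}\int_0^{t_0}\cD_t\,dt .
\end{equation}
The limit \eqref{eq:limF} also holds for $F\in\cA$ and $F=\nabla(\zeta*\chi)$. The limit \eqref{eq:limq} also holds for $u=\sd\chi$ and $u=\sd G$, $G\in\cA$.
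\end{lem}
\begin{proof}
Weighted by $Y_r$, the measures in \eqref{eq:limF} have mass at most $Cr^d$, by \eqref{eq:area} and Lemma~\ref{lem:geom}. By \eqref{eq:hell}, they are invariant under resampling in $B_r$, up to $o(1)$ in total variation. Lemma~\ref{lem:defect} shows that $Y_r\le Y_{r'}$ for $r\le r'$ up to a negligible event, and that each $Y_{r'}$ is approximated by local functions, uniformly in $L$. In particular, local marginals are bounded by multiples of a Poisson law, up to $o(1)$. We can thus extract limits on bounded measurable local functions. These limits are consistent in $r$, satisfy the DLR equations and are translation invariant.

By \eqref{eq:q} and the Cauchy--Schwarz inequality, the left side of \eqref{eq:limq} is at most $(4L^{3-d}\int\cD_t\,dt)^{1/2}\|\varphi u\|_\bQ+o(1)$. This gives $\psi$ and \eqref{eq:fisher}. The identity $D_xq_y=D_yq_x$, tested against local functions times $Y_r$ with $x,y\in B_r$, shows that $\psi$ is closed.

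The extensions follow by truncating the defect radius. By Lemma~\ref{lem:geom}, the observables are of the previous type when this radius is at most $k$. Lemma~\ref{lem:defect} bounds the rest.

Consider $\sd\chi$, and let $m$ be the largest of the defect radii at $y$ of the two endpoints and the capped number of particles near $y$. Adding $y$ changes $\chi$ only in $B(y,Cm)$, and only if $\Gamma$ meets this ball or $m\ge c\ell$. Use \eqref{eq:q} at the endpoint that carries the defect, or at $e_-$ if $m$ is the particle number. By Lemma~\ref{lem:defect}, edges with $m\ge k$ contribute at most
\begin{equation}\label{eq:trunc}
Ce^{-ck}\sqrt{L^{d-1}\cD}+\Err .
\end{equation}
Finally, for $G\in\cA$ and $y$ far from $x$, $D_y(G\circ\tau_x)$ vanishes unless $e_-\setminus B(x,r)$ has a defect of size $c|y-x|$ at $x$. So the same bound applies.
\end{proof}

\section{Flatness of interface measures}\label{sec:flat}

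In this section $Q$ is an interface measure. The estimates are uniform in the grid.

\begin{lem}[Density bounds]\label{lem:density}
For large $R$, the following hold outside a set of measure $e^{-R^c}$. First, $|\Gamma\cap B_R|\le CR^{d-1}$. Second, if $\Gamma$ meets $B_R$, then $\{\chi=0\}$ and $\{\chi=1\}$ both have volume at least $cR^d$ in $B_{4R}$, and $|\Gamma\cap B_{5R}|\ge cR^{d-1}$.
\end{lem}
\begin{proof}
A long part of $\Gamma$ that avoids $\cR$ or $\cB$ is a defect. By Lemma~\ref{lem:defect}, we may therefore assume that $Y_{CR}=1$, that $\fd(0)\le R$, and that $\fd\le R^{1/(2d)}$ in $B_{10R}$ outside a set of volume $1$.

Condition on the exterior of $B_{10R}$ and fix an integer $\varrho\in[R,8R]$. Reveal the red particles joined to the exterior by paths outside $B_\varrho$. Let $Z$ be the part of $B_\varrho$ within distance $1$ of them. Deleting the particles in $Z$ produces a law bounded by $e^{z|Z|}$ times a cluster measure. By \eqref{eq:peierls}, the chains of $B_{\varrho-2}$ with at least $R^{1/4}$ cells contain at most $z|Z|+R^{1/4}/2$ cells, except with probability $2e^{-R^{1/4}/2}$. This number is either $0$ or at least $R^{1/4}$, so it is at most $2z|Z|$. Since $Z\subset U_r$, we get, with $h=CR^{1/4}$,
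\[
|\Gamma\cap B_{\varrho-h}|\le2z\,|U_r\cap(B_\varrho\setminus B_{\varrho-1})| .
\]
This proves the upper bound.

Put $v(\varrho)=|U_r\cap B_\varrho|$. The set $U_r$ is a union of balls of radius $20$, so its perimeter is locally bounded, and its boundary follows $\Gamma$. The isoperimetric inequality and an average over $\varrho$ give
\[
v(\varrho)^{(d-1)/d}\le C\,\frac{v(\varrho+4h)-v(\varrho)}h .
\]
If $\Gamma$ meets $B_R$, then $v(R+2h)\ge c$. Iterating, we find $v(4R)\ge cR^d$. The same holds for $U_b$. By Lemma~\ref{lem:geom}, $|I\cap B_{4R}|\le CR^{d-1/2}$, so both values of $\chi$ occupy volume $cR^d$. The relative isoperimetric inequality gives the last claim.
\end{proof}

By translation invariance, it follows that for every invariant set $A$ of positive measure and all large $R$,
\begin{equation}\label{eq:cover}
c_AR\le Q(A;\ \Gamma\text{ meets }B_R)\le CR .
\end{equation}
Combine this with Lemmas~\ref{lem:mix} and~\ref{lem:defect}. For an event $E$ in a convex set $W\subset B_r$ we obtain
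\begin{equation}\label{eq:pure}
Q\big(E;\ cr\le\dist(W,\Gamma)\le Cr,\ \chi=1\text{ on }W\big)\le Cr\big(\pi^r(E)+e^{-cr}\big),
\end{equation}
and similarly with $\chi=0$ and $\pi^b$.

\begin{lem}[Flatness]\label{lem:flat}
Every interface measure is a mixture of ergodic interface measures $Q$ for which $n=-Q(\nabla(\zeta*\chi)(0))$ is a unit vector. Take coordinates and a grid with $n=e_d$. Then $Q$ is the product of Lebesgue measure on vertical shifts and a horizontally ergodic probability $P$ on configurations modulo vertical shifts. Almost surely,
\[
\sup\{|x_d|:\ x\in\Gamma,\ |x'|\le R\}=o(R),
\]
with $\chi=1$ below $\Gamma$ and $\chi=0$ above $\Gamma$.
\end{lem}
\begin{proof}
For invariant sets $A$, put $N(A)=-Q(\nabla(\zeta*\chi)(0);A)$. This is a finite vector measure, and $Q(\chi(0)-\chi(v);A)=v\cdot N(A)$.

Suppose that $N$ vanishes on all invariant subsets of $A$. By the Hahn--Banach theorem, $\nabla(\zeta*\chi)$ is then an $L^1(A)$-limit of sums of coboundaries. So $\nabla(\zeta_r*\zeta*\chi)\to0$ in $L^1(A)$, and $Q(|\chi(Rv)-\chi(0)|;A)=o(R)$ uniformly for $|v|\le8$. By Lemma~\ref{lem:density} and \eqref{eq:cover}, this forces $Q(A)=0$. Hence $n=dN/d|N|$ is defined $Q$-almost everywhere.

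Fix $v$ and consider the Hopf decomposition of $\tau_v$ \cite{aaronson}, whose two parts are translation invariant. On the conservative part, upward and downward jumps of $j\mapsto\chi(jv)$ have equal measure, so $v\cdot N=0$ there. On the dissipative part, $\Gamma$ meets each tube around $\R v$ in a bounded set. There $v\cdot N$ is the integral of $\chi(-\infty v)-\chi(+\infty v)$ over the space of orbits. So, almost everywhere on $\{n\cdot v>0\}$, the action is dissipative and these two limits are $1$ and $0$.

In particular, $n$ is unaffected by local modifications. Conditioning on $n$ therefore preserves the DLR equations, and we may assume that $n=e_d$. Then $Q=P\otimes\mathrm{Leb}$, where $P$ has mass $|N|$. The height
\[
h(x')=\int\big(\chi(x',x_d)-\un_{x_d<0}\big)\,dx_d
\]
has integrable increments, which are centred on every invariant set.

An invariant set is approximated in $P$-measure by events that depend on $(\om,\chi)$ in a distant vertical cylinder. A local modification changes $(\om,\chi)$ on a bounded set only, so it does not affect invariant sets. The ergodic components of $P$ thus give interface measures.

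By the ergodic theorem, the set of $|x'|\le2R$ with $|h(x')-h(0)|>\delta R$ has density $o(1)$. Also, the cells of $\Gamma$ at vertical distance more than $k$ from $h$ have a density per unit area that vanishes as $k\to\infty$. So only $o(R^{d-1})$ cells of $\Gamma$ over $|x'|\le2R$ lie beyond height $2\delta R$. By Lemma~\ref{lem:density} and the Borel--Cantelli lemma, a point of $\Gamma$ over $|x'|\le R$ beyond height $3\delta R$ would produce $c(\delta R)^{d-1}$ such cells.
\end{proof}

We record two consequences. First, by Lemmas~\ref{lem:defect} and~\ref{lem:density}, the following holds in $B_R$ with probability tending to $1$: the set $\cR$ lies below height $o(R)$, the set $\cB$ lies above height $-o(R)$, and each contour of any given grid lies between these heights or has diameter at most $R^{1/3}$. Second, by \eqref{eq:pure}, the densities along a vertical unit cylinder converge almost surely to those of $\pi^b$ upward and to those of $\pi^r$ downward.

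The next lemma is the core of Theorem~\ref{thm:class}. Its proof uses only the results above, and we give it in Section~\ref{sec:unique}.

\begin{lem}[Uniqueness]\label{lem:unique}
Two measures as in Lemma~\ref{lem:flat} with the same $n$ are equal.
\end{lem}

The measure of Lemma~\ref{lem:limit} can therefore be written
\[
\bQ=dt\int V_t(dx,dn)\,Q_n(d\om).
\]
Taking $F=\nabla(\zeta*\chi)$ in \eqref{eq:limF} gives \eqref{eq:w1} for any weak limit $\bar\chi$ of $\nu_t(\chi(L\,\cdot))$. For the laws of Section~\ref{ss:static}, this identity forces $V\ne0$. So $Q_n$ exists for some $n$, and then for every $n$ by rotation. This will complete the proof of Theorem~\ref{thm:class}.

\section{Entropy bounds}\label{sec:entropy}

\begin{lem}\label{lem:lower}
Under \eqref{eq:slow}, for all $t_1<t_2$,
\[
\sigma\int_{t_1}^{t_2}|V_t|\,dt\le\liminf L^{1-d}\int_{t_1}^{t_2}\cH(\nu_t)\,dt.
\]
\end{lem}
\begin{proof}
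Fix $\eps>0$, then $\delta$ small, then $m$ large. Choose a finite $\delta^2$-net of directions, with a grid for each. Let $J$ be the largest number of cut plates on these grids whose enlargements are disjoint and lie in the centred cube of side $mM$. Put $F=JY_{2dmM}$.

Under $Q_n$, a plate placed along the interface in a nearby direction of the net is cut with probability tending to $1$ as $M\to\infty$. Tiling the section of the cube and integrating over the normal shift, we get
\[
\liminf_{M\to\infty}\frac{Q_n(F)}{m^dM}\ge1-\eps.
\]

Partition space into cubes of side $mM$. Let $F_{\rm tot}$ be the sum of $F$ over the cubes in $L$ times a compact subset of $\Omega$. By Lemma~\ref{lem:plate}, $j$ given plates with disjoint enlargements are all cut with probability at most $e^{-(\sigma-\eps)jM^{d-1}}$.

Let $\mathcal S$ be the set of cubes that meet $\Gamma$. Then $|\Gamma|\ge cM|\mathcal S|$, and the components of $\mathcal S$ have at least $c_M\ell$ cubes. Only cubes near $\mathcal S$ contribute to $F_{\rm tot}$, and each offers at most $M^{C}$ families of plates, where $C=C(m,\delta)$. Therefore, for large $M$ and then large $L$,
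\[
\pi\big(e^{(\sigma-\eps)M^{d-1}F_{\rm tot}-\eps|\Gamma|}\big)\le\sum_{\mathcal S}\big(M^{C}e^{-c\eps M}\big)^{|\mathcal S|}\le2 .
\]
Apply the entropy inequality and \eqref{eq:area}, and average over the position of the partition. Then let $L\to\infty$, $M\to\infty$ and $\eps\to0$, in this order.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
Choose $\delta$ small and $M$ large, nearly realizing \eqref{eq:sigma}. Cover all but a fraction $O(\delta)$ of $L\partial K$ by tangent plates with disjoint enlargements. By Lemma~\ref{lem:plate}, they are all cut with probability at least $\exp(-(\sigma+\eps)\Per K\,L^{d-1})$. Empty a neighbourhood of their lateral faces and of the uncovered part of $L\partial K$, at a cost $e^{C\delta L^{d-1}}$. Now no cluster crosses the $CM$-neighbourhood of $L\partial K$.

Given the configuration in this neighbourhood, with probability tending to $1$ there is no chain of diameter $c\ell$ outside it. Each component of $LK$, and of its complement, then carries a single big cluster away from the surface. With probability bounded below, these are red in $LK$ and blue outside. A diagonal argument concludes, and Lemma~\ref{lem:lln} gives the profile.
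\end{proof}

\section{The linearized equation}\label{sec:linear}

Let $Q$ be an interface measure. For a site $y$, let $Q^y$ be its restriction to the configurations for which $y$ is admissible. Put
\[
\cE^y_\Lambda(u)=Q^y\Big(z\int_\Lambda(D_xu)^2\,\un_{\om+x+y\text{ admissible}}\,dx\Big).
\]
Let $(K\psi)_y=z\int\psi_x\,dx$, the integral being over the sites $x$ that are admissible for $\om$ but not for $\om+y$. The operator $K$ is bounded and symmetric. With $y$ at the origin, define
\[
a(\psi)=\|\psi\|_Q^2+\langle K\psi,\psi\rangle_Q+z\sum_y\cE^y_{\R^d}(\psi_y).
\]

\begin{lem}\label{lem:kernel}
\textup{(a)} Every square integrable form has $a(\psi)\ge0$.

\textup{(b)} If $\psi$ is closed and orthogonal to $\sd G$ for all $G\in\cA$, then $a(\psi)=0$.

\textup{(c)} If $Q$ is ergodic, then $\{a=0\}$ has dimension at most one.
\end{lem}
\begin{proof}
In this proof the bracket \eqref{eq:gnz} refers to $Q$. For a function $\phi$ of edges with bounded spatial support, put
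\[
D^*\phi=\sum_{y\in\om}\phi_y(\om-y)-z\int\phi_y\,dy.
\]
Computing $D_xD^*\phi$ and applying GNZ gives the Bochner identity
\begin{equation}\label{eq:bochner}
[\psi\,DD^*\phi]=[\psi\phi]+[K\psi\,\phi]+Q\Big(z^2\iint D_y\psi_x\,D_x\phi_y\,dx\,dy\Big).
\end{equation}

(a) Truncate $\psi$, restrict it to sites in $B_R$, and multiply it by $Y_r$ with $r>R+2$. Use the result as both arguments in \eqref{eq:bochner}. The left side is the integral of a square, and the last term is at most $Q(z^2\iint(D_x\phi_y)^2)$. Remove the truncations, divide by $|B_R|$ and let $R\to\infty$.

(b) Take $\phi_y=g(y)G\circ\tau_y$ with $G\in\cA$. Then $D^*\phi$ belongs to $\cA$ after truncation of the particle number, so the left side of \eqref{eq:bochner} vanishes. Fix $y$ at the origin, and put $u=\psi_y$ and $v=-\psi_y-(K\psi)_y$. Since $\psi$ is closed, we get
\begin{equation}\label{eq:weakeq}
\cE^y_{\R^d}(u,G)=(v,G)\qquad\text{for all }G\in\cA,
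\end{equation}
with the scalar product of $L^2(Q^y)$. We claim that $\cE^y_{\R^d}(u)\le(v,u)$. Together with (a), this proves (b).

Let $\mathcal R_r$ be the operator that runs the dynamics in $B_r$ for an exponential time of mean $1/\alpha$, with $y$ and the exterior frozen. It is a self-adjoint contraction and preserves $\cA$. For $w=\mathcal R_rG$ we have $\cE^y_{B_r}(u,w)=\alpha(u,G-w)$.

The sites $x\notin B_r$ contribute $o(1)$ to $\cE^y_{\R^d}(u,w)$ as $r\to\infty$. To see this, couple the processes started from $\om$ and from $\om+x$. Discrepancies spread only through birth attempts, so they reach $B_{|x|/2}$ with probability at most $Ce^{-c|x|}$. If they do not, the final values of $G$ can differ only if one final configuration has a defect of size $c|x|$ after a fixed ball is erased. Stationarity, GNZ and Lemma~\ref{lem:defect} then bound the contribution of each unit cube of sites $x$ by $C\|u\|e^{-c|x|}$.

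So \eqref{eq:weakeq} yields $\alpha(u,G-\mathcal R_rG)-(v,\mathcal R_rG)\to0$. By density, this also holds for $G=u$. Now
\[
\alpha(u,u-\mathcal R_ru)=\min_w\big\{\cE^y_{B_r}(w)+\alpha\|w-u\|^2\big\},
\]
and the minimum is attained at $\mathcal R_ru$. It increases with $r$, so it is at most $\|v\|\|u\|$. Hence $\|\mathcal R_ru-u\|\le C\alpha^{-1/2}$, and the minimum is at most $(v,u)+C\alpha^{-1/2}$. Let $\alpha\to\infty$ and then $r\to\infty$ to get the claim.

(c) Change the sign of $\psi_y$ at blue sites. This replaces $K$ by $-K$ in $a$, so that $a(|\psi|)\le a(\psi)$. By (a), the null set of $a$ is a vector space, and it is stable under absolute values.

Let $\psi\ge0$ be in this space. It is $a$-orthogonal to every form of finite energy, in particular to $g^2/(\psi+\eps)$ with $g=Y_r$. Picone's identity gives
\[
\Big\langle K\psi,\frac{g^2}{\psi+\eps}\Big\rangle_Q+\int(\psi+\eps)(\psi'+\eps)\Big(D\frac g{\psi+\eps}\Big)^2\le C_r .
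\]
Here the integral is the one defining $\cE^y$, and $\psi'$ is the value at the other endpoint. Letting $\eps\to0$, we see that $\{\psi=0\}$ is invariant under births, deaths, and jumps of $y$ to a conflicting site. After a large ball is emptied, these jumps move $y$ anywhere in it. By ergodicity, either $\psi=0$ or $\psi>0$ almost everywhere. So every nonzero null vector has a strict sign, and no two of them are orthogonal.
\end{proof}

Let $\psi^*$ be the element of least norm in the closure of $\{\sd\chi+\sd G\}$ in $L^2(Q^\circ)$. By Lemma~\ref{lem:defect} these forms are square integrable, so $\mu<\infty$. The form $\psi^*$ is closed, orthogonal to every $\sd G$, and invariant under the orthogonal group. Its restrictions $\psi_n^*$ to the measures $Q_n$ can thus be defined for every $n$, and
\begin{equation}\label{eq:psistar}
a(\psi_n^*)=0,\qquad\|\psi^*_n\|^2_{Q_n}=\langle\psi^*_n,\sd\chi\rangle_{Q_n}=\mu .
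\end{equation}

\section{Proof of Proposition~\ref{prop:weak}}\label{sec:limit}

We first establish a balance of forces with unknown coefficients. We then identify the coefficients on droplets held at rest by a field.

\subsection{Droplets at rest}\label{ss:static}

Fix a ball $B\Subset\Omega$, and let $\xi$ be the field associated with $\partial B$ as in Section~\ref{sec:result}. Put $\varphi=\sigma\dv\xi+\varphi_+-\varphi_-$, where $\varphi_+$ and $\varphi_-$ are nonzero, nonnegative bumps inside and outside $B$. On $\partial B$ we have $\varphi=\sigma H$. Consider $\nu=Z^{-1}e^{\mathcal F/L}\pi$ for the two choices
\[
\mathcal F_1=\int\varphi(x/L)\,\Theta(u(x))\,dx,\qquad\mathcal F_2=\int\varphi(x/L)\,(\chi+G)(\tau_x\om)\,dx .
\]
Here $u$ is as in Lemma~\ref{lem:lln} and $G\in\cA$. The smooth function $\Theta$ equals $0$ near $(-\infty,\rho_-]$ and $1$ near $[\rho_+,\infty)$.

In both cases $\cH(\nu)\le CL^{d-1}$, by \eqref{eq:area}. For $\mathcal F_1$, Lemma~\ref{lem:lln} gives $\cD\le CL^{d-9/4}$. For $\mathcal F_2$ we have $|D\mathcal F_2|\le C\ell^d$, so the ratio of the values of $f$ at the ends of an edge tends to $1$ uniformly. Lemma~\ref{lem:defect} then gives $\cD\le CL^{-2}(L^{d-1}+\Err)$. Hence $\cD\le CL^{d-3}$, the limit current is $\psi=\varphi\,\sd(\chi+G)$, and equality holds in \eqref{eq:fisher}, with a true limit.

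Jensen's inequality and Proposition~\ref{prop:initial} give
\[
L^{1-d}\log Z\ge\int_B\varphi-\sigma\Per B-o(1)=\int\varphi_+-o(1).
\]
Since $\cH(\nu)=\nu(\mathcal F)/L-\log Z$, Lemma~\ref{lem:lower} and \eqref{eq:w1} imply
\[
\sigma\int(1-\xi\cdot n)\,dV+\int\varphi_+(1-\bar\chi)+\int\varphi_-\bar\chi\le0 .
\]
So, in both cases, $\bar\chi=\un_B$ and $V$ is the area measure of $\partial B$ with its outer normal.

\subsection{The stress}

For a vector field $W$ with compact support, put
\[
\mathcal S(W)=\sum_{x\in\om^r}W(x)\cdot\nabla\log b(x,\om^r-x)+\int b(x,\om^r)\dv W\,dx .
\]
With $\bar F=\pi(F|\om^r)$, GNZ gives
\begin{equation}\label{eq:virial}
\pi(F\,\mathcal S(W))=\pi\Big(\int W\cdot\nabla b\ D_x\bar F\,dx\Big).
\end{equation}
Let $A=(\om^r)^{+1}$, with outer normal $n_A$. The sum in $\mathcal S(W)$ equals
\[
-z\int_A\dv W+z\int_{\partial A}\big(W(x)-W(x-n_A)\big)\cdot n_A .
\]
A union of unit balls has locally bounded perimeter. Hence $\mathcal S(\zeta*W)=\int S_x:\nabla W\,dx$, where the matrix $S_x$ is bounded, smooth in $x$, and determined by $\om\cap B(x,3)$.

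Expand $D_x\bar F$ along deletions of blue particles, as in Lemma~\ref{lem:crude}. Then \eqref{eq:virial} becomes
\begin{equation}\label{eq:ward}
-\pi(F\dv S_x)=[J_x\,DF].
\end{equation}
The vector $J_x$ is a bounded local function of edges, carried by sites in $B(x,2)$. Both $S$ and $J$ are covariant under rigid motions. The identity \eqref{eq:ward} holds for any measure that satisfies the DLR equations in $B(x,5)$.

Take $F=f$ for the choice $\mathcal F_1$ and $W=\zeta*X(\cdot/L)$, and integrate by parts in \eqref{eq:virial}. The term containing $\dv W$ is $o(L^{d-2})$, by Lemma~\ref{lem:lln}. By GNZ, the other term is
\[
-\frac1L\,\nu\Big(\sum_{x\in\om^r}W(x)\cdot\nabla_x\mathcal F_1\Big)=\frac1L\,\nu\Big(\int(\varphi X)(x/L)\cdot\nabla\Theta(u)\,dx\Big)+o(L^{d-2}).
\]
Therefore, for this law,
\begin{equation}\label{eq:laplace}
L^{1-d}\,\nu\Big(\int S_x:\nabla X(x/L)\,dx\Big)\to-\sigma\int_{\partial B}H\,X\cdot n .
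\end{equation}

By isotropy, the means of $S$ in the pure phases are $p^r\,\mathrm{Id}$ and $p^b\,\mathrm{Id}$. The proof of Lemma~\ref{lem:lln} applies to $S$ and shows that the expectation in \eqref{eq:laplace} is $L^d((p^r-p^b)\int_B\dv X+o(1))$. Thus $p^r=p^b$. From now on we subtract this constant from $S$.

\subsection{The balance of forces}

Let $\vartheta$ be smooth, equal to $0$ on $[0,10]$ and to $1$ on $[11,\infty)$. Put
\[
\theta^b=\un_{U_b}\,\vartheta(\dist(\cdot,\cR)),\qquad\theta^r=\un_{U_r}\,\vartheta(\dist(\cdot,\cB)),\qquad\theta^0=1-\theta^b-\theta^r .
\]
These functions are Lipschitz, and $\theta^0,\nabla\theta^b,\nabla\theta^r$ vanish outside $I$.

Let $\bar S^b_x$ be the mean of $S_x$ under the Dirichlet measure with domain $\R^d\setminus\cR^{+2}$. Define $\bar S^r_x$ by exchanging the colours in the measure. By \eqref{eq:ward} with $F=1$, we have $\dv\bar S^b=0$ on the support of $\theta^b$. Also $|\bar S^b_x|\le Ce^{-c\dist(x,\cR)}$. The excess stress is
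\[
\Sigma=\theta^0S+\theta^b\bar S^b+\theta^r\bar S^r .
\]
It decays exponentially away from $I$. By Lemmas~\ref{lem:geom} and~\ref{lem:defect}, \eqref{eq:limF} holds for $F=\Sigma$.

\begin{lem}\label{lem:force}
Under \eqref{eq:slow},
\begin{equation}\label{eq:forcea}
L^{1-d}\iint\nu_t(S_x):\nabla X(t,x/L)\,dx\,dt\to\bQ(\Sigma:\nabla X).
\end{equation}
Moreover, there are covariant, vector valued, square integrable forms $T_k$, independent of the laws $\nu_t$, such that if $\int\cD_t\,dt\le\Lambda L^{d-3}$, then
\begin{equation}\label{eq:forceb}
|\bQ(\Sigma:\nabla X)-\langle\psi,X\cdot T_k\rangle_\bQ|\le Ce^{-ck}\sqrt\Lambda\,\|X\|_\infty .
\end{equation}
\end{lem}
\begin{proof}
For $i\in\{r,b\}$ and $m\le\ell/2$, let $S^{i,m}_x=\pi(S_x|\cG^i_{B(x,m)})$. Big $2$-clusters are frozen, so $\theta^i$ is measurable for this conditioning. Where $\theta^i(x)\ne0$, the comparison of Dirichlet measures gives
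\begin{equation}\label{eq:Sm}
|S_x^{i,m}-\bar S^i_x|\le Ce^{-cm}+C\un_{\fd(x)\ge cm}.
\end{equation}
We have $S-\Sigma=\sum_i\theta^i(S-\bar S^i)$. Use \eqref{eq:hell} and \eqref{eq:Sm} with $m=\lfloor\ell/2\rfloor$. The contribution of this difference is at most $L^{o(1)}\sqrt{L^d\cD}+\Err$, whose time integral is $o(L^{d-1})$. This proves \eqref{eq:forcea}.

Apply \eqref{eq:ward} to $F=f\,\theta^0(x)X(x/L)$ and integrate in $x$. An edge with site in $B(x,2)$ does not change $\theta^0(x)$, unless it makes some $2$-cluster big. The latter requires $\fd(x)\ge c\ell$ at $e_-$, so such edges contribute $O(\Err)$. Next, integrate by parts using $\dv\bar S^i=0$. We find
\[
\frac1L\,\nu\!\int\Sigma:\nabla X=\Big[q\int\theta^0X\cdot J_x\,dx\Big]+\sum_i\nu\!\int X\cdot(S-\bar S^i)\nabla\theta^i+O(\Err).
\]
In the last term, write
\[
S-\bar S^i=(S-S^{i,k})+\sum_{k\le m<\lfloor\ell/2\rfloor}(S^{i,m}-S^{i,m+1})+(S^{i,\lfloor\ell/2\rfloor}-\bar S^i).
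\]
The last bracket contributes $O(\Err)$. The $m$th term of the sum is centred given $\cG^i_{B(x,m+1)}$, and it is multiplied by a function carried by $I$. By \eqref{eq:hell}, \eqref{eq:Sm} and Lemmas~\ref{lem:geom}, \ref{lem:gap} and~\ref{lem:defect}, it contributes at most
\[
Cm^C\exp(m^{1/3}-cm)\sqrt{L^{d-1}\cD}+\Err .
\]
Finally, Lemma~\ref{lem:crude} represents $S_x-S^{i,k}_x$ by a bounded local function $j^i_x$ of edges. Put
\[
T_k=\int\Big(\theta^0(x)J_x+\sum_ij^i_x\,\nabla\theta^i(x)\Big)dx .
\]
This form is bounded and vanishes unless $I$ is within distance $k+2$. So \eqref{eq:limq} extends to it by truncation, and \eqref{eq:forceb} follows.
\end{proof}

\subsection{Identification of the coefficients}

By uniqueness and covariance, $Q_n(\Sigma)=\alpha(\mathrm{Id}-n\otimes n)+\alpha'\,n\otimes n$ for some constants $\alpha,\alpha'$. Compare \eqref{eq:laplace} with \eqref{eq:forcea} for arbitrary $X$. This gives the Kirkwood--Buff formula
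\begin{equation}\label{eq:kb}
Q_n(\Sigma)=-\sigma(\mathrm{Id}-n\otimes n).
\end{equation}
Similarly, $\langle\psi_n^*,T_k\rangle_{Q_n}=\alpha_kn$ for some constant $\alpha_k$. Apply \eqref{eq:forceb} to the choice $\mathcal F_2$, and let $G$ run through a minimizing sequence for \eqref{eq:mu}. We obtain
\begin{equation}\label{eq:einstein}
\alpha_k\to-1\quad\text{as }k\to\infty .
\end{equation}
In particular $\psi^*\ne0$, that is, $\mu>0$.

We now return to the dynamics. By \eqref{eq:dyn} and \eqref{eq:prepared}, all of Lemma~\ref{lem:limit} applies. Use \eqref{eq:dyn} for the observable $L^{-d}\int\varphi(t,x/L)G(\tau_x\om)\,dx$, whose mean is $O(1/L)$. This gives $\langle\psi,\varphi\,\sd G\rangle_\bQ=0$ for all test functions $\varphi$ and all $G\in\cA$.

The proof of Lemma~\ref{lem:kernel}(b) applies to $\bQ$, with $(t,x)$ as a parameter, and gives $a(\psi)=0$. By part (a), $a(\psi)$ vanishes on almost every component $Q_n$. By part (c) and \eqref{eq:psistar},
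\[
\psi=\lambda(t,x,n)\,\psi_n^*,\qquad\|\psi\|^2_\bQ=\mu\iint\lambda^2\,dV_t\,dt .
\]

Use \eqref{eq:dyn} again, with $\chi$ in place of $G$. The bound \eqref{eq:trunc} gives equicontinuity in time, and \eqref{eq:psistar} gives $\partial_t\bar\chi=-\mu\int\lambda\,V_t(\cdot,dn)$. Equation \eqref{eq:w3} follows from \eqref{eq:forceb}, \eqref{eq:kb} and \eqref{eq:einstein}. Inequality \eqref{eq:w2} follows from \eqref{eq:dyn}, \eqref{eq:prepared}, \eqref{eq:fisher} and Lemma~\ref{lem:lower}. Since \eqref{eq:w1} was proved in Section~\ref{sec:flat}, Proposition~\ref{prop:weak} is established.\qed

\section{Proof of Lemma~\ref{lem:unique}}\label{sec:unique}

Let $Q=P\otimes\mathrm{Leb}$ and $Q'=P'\otimes\mathrm{Leb}$ be as in Lemma~\ref{lem:flat}, with $n=e_d$. In Steps 1--3 we show that, in a cylinder of side $R$, each of them minimizes the free energy up to $O(R^{d-2})$. In Steps 4--6 we deduce that two independent interfaces cannot cross, since uncrossing them would gain more than $R^{d-2}$. In Step 7 we slide one interface through the other.

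\medskip\noindent\textbf{Step 1: patterns.}
Let $Z=[0,R]^{d-1}\times\R$, where $R$ is a multiple of the cell side, and call $\partial Z$ the wall. A \emph{pattern} is a pair $(\cC,\eta)$. Here $\cC\subset Z$ is a finite set of cells, each of whose maximal chains comes within distance $100$ of the wall. The second component $\eta$ is a colourless configuration in $A'=\cC^{+50}\cap Z$ whose empty cells are those of $\cC$. With $A=\cC^{+100}\cap Z$, its weight is
\[
\fw(\cC,d\eta)=2^{\Delta(\eta)}p^{-\#A'}\,\mathrm{Poisson}(d\eta)\,\pi^b(A\text{ is occupied}).
\]
The pattern is \emph{blocking} if, when all other cells of $Z$ are occupied, no cluster in $Z$ joins the two ends of the cylinder.

The \emph{trace} of $\cC$ is its part within distance $100$ of the wall. Let $N_j$ be the number of cubes of side $2^j$ needed to cover the part of $\cC$ within distance $200\cdot2^j$ of the wall. Put $\kappa(\cC)=\sum_{2^j\le R}N_j$. Then
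\[
\sum_{x\in\cC}e^{-c\dist(x,\partial Z)}\le C\kappa(\cC),
\]
the sum being over cells.

Now let a finite family of contours be cut into patterns by adjacent translates of $Z$. By Lemmas~\ref{lem:factor} and~\ref{lem:mix}, its probability under a cluster measure with distant boundary is
\begin{equation}\label{eq:product}
\prod_j\fw(\cC_j,d\eta_j)\,e^{O(\kappa(\cC_j))} .
\end{equation}
Indeed, cutting along the walls changes $\Delta$ and the sets $A,A'$ by $O(\sum\kappa(\cC_j))$. The occupation probabilities are compared one cell at a time. The same estimate holds for a single pattern in a box with free boundary conditions on the wall.

Under $Q$, the set $\Gamma\cap Z$ and the particles near it form a blocking pattern, since filling finite contours cannot join two infinite clusters. By \eqref{eq:cover}, the mean of $N_j$ under $P$ is at most $C(R/2^j)^{d-2}$. Here and below, the vertical offset of the grid is uniform. Since $d\ge3$,
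\begin{equation}\label{eq:kappa}
E_P\,\kappa\le CR^{d-2}.
\end{equation}

\medskip\noindent\textbf{Step 2: reflection.}
Divide $Z$ into cubes of side $R$. We claim that, for each finite set $\mathcal S$ of these cubes,
\begin{equation}\label{eq:reflect}
\int e^{-C\kappa}\,d\fw\le e^{-\sigma R^{d-1}},
\end{equation}
the integral being over the blocking patterns that meet exactly the cubes of $\mathcal S$.

Call a cell along the wall, at distance at least $5$ from $\cC$, \emph{low} if it is joined to the lower end of $Z$ when all cells outside $\cC$ are occupied. This property is constant on connected sets of such cells. By dyadic refinement, patterns with $\kappa=m$ have at most $e^{Cm}$ possible traces. For each trace there are at most $e^{Cm}$ possible sets of low cells.

Fix $m$, the trace and the low cells, and let $w$ be the total weight of the corresponding patterns. Cover the base of a large plate by $n$ cylinders. Place such a pattern in each of them, reflected so that the data agree across every wall. Distinct choices give disjoint events, of total probability at least $(we^{-Cm})^n$ by \eqref{eq:product}.

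At a further cost $e^{Cmn}$, empty the cells within distance $2$ of a wall and within distance $10$ of a pattern. A path can then pass from a low cell only to low cells of the next cylinder, so no path crosses the plate. By \eqref{eq:peierls}, the plate is then cut with conditional probability at least $1/2$. Letting $M\to\infty$ and $\delta\to0$ in \eqref{eq:sigma}, we get $w\le e^{-\sigma R^{d-1}+Cm}$. Summing gives \eqref{eq:reflect}.

\medskip\noindent\textbf{Step 3: $Q$ is nearly optimal.}
Consider patterns modulo vertical grid translations. Call a pattern \emph{heavy} if the density of its law under $P$ with respect to $\fw$ exceeds $\exp(\sigma R^{d-1}+KR^{d-2})$. We claim that, uniformly in $R$,
\begin{equation}\label{eq:heavy}
P(\text{heavy})\le CK^{-1/2}.
\end{equation}

Let $2\alpha$ be this probability. Take $\delta$ small and $M$ large, nearly realizing \eqref{eq:sigma}. Let $\Pi$ be a horizontal plate centred at the origin, whose base contains $n=\lfloor M/R\rfloor^{d-1}$ cylinders. Let $E$ be the event that
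\begin{itemize}
\item the flatness statements of Section~\ref{sec:flat} hold in $B_{CM}$, with $\Gamma$ between heights $\pm\delta M/4$;
\item at least $\alpha n$ of the patterns are heavy;
\item $\sum_j\kappa(\cC_j)\le C\alpha^{-1}nR^{d-2}$.
\end{itemize}
By Markov's inequality and \eqref{eq:kappa}, $Q(E)\ge c\alpha$.

Condition on the positions outside $\Pi^+$ and on the colours of the infinite exterior clusters. The conditions compatible with $E$ have measure at most $M^C$. The conditional law is a cluster measure $\gamma$, conditioned not to join the infinite red and blue clusters. This last event occurs if $\Pi$ is cut and we empty the lateral faces of $\Pi$ and $\Pi^+$ and a horizontal ring between them. By Lemma~\ref{lem:plate}, some such $\gamma$ therefore satisfies
\[
\gamma(E)\ge\exp\big(-(\sigma+\eps)M^{d-1}\big),
\]
where $\eps$ can be made arbitrarily small.

For an upper bound, fill a layer around the $n$ cylinders, at a cost $e^{C\delta M^{d-1}}$, and use \eqref{eq:product}. The cubes met by $\Gamma$ are connected to the lateral boundary, so they can be chosen in at most $\exp(C\alpha^{-1}nR^{d-2})$ ways. Given these cubes, apply \eqref{eq:reflect} to the patterns that are not heavy. Heavy patterns have total weight at most $\exp(-\sigma R^{d-1}-KR^{d-2})$ for each vertical position. Hence
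\[
\gamma(E)\le\exp\big(C\delta M^{d-1}-\sigma nR^{d-1}+(C\alpha^{-1}-\alpha K)nR^{d-2}\big).
\]
Letting $M\to\infty$ and $\delta,\eps\to0$ gives $K\le C\alpha^{-2}$, which is \eqref{eq:heavy}.

\medskip\noindent\textbf{Step 4: two copies.}
Let $\MM=Q\otimes Q'$. In a pair $(\om,\om')$, join red and blue particles at distance at most $1$; they belong to different copies. A component with more than one particle is called a \emph{pair cluster}. It is \emph{positive} if its red particles belong to $\om$, and \emph{negative} otherwise. \emph{Flipping} a component moves each of its particles to the other copy.

By the DLR equations, the signs of the finite pair clusters are independent and uniform, given the unsigned configuration and the signs of the infinite ones. We shall prove that
\begin{equation}\label{eq:nocross}
\text{infinite pair clusters of opposite signs do not coexist, $\MM$-a.e.}
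\end{equation}

To localize, say that $x$ is \emph{marked} if the following holds for all dyadic $r\ge r_0$. In the vertical unit cylinder through $x$, the total blue density between relative heights $r$ and $2r$ exceeds that between $-2r$ and $-r$ by at least $1.5z$. This event depends only on the unsigned blue particles. As $r_0\to\infty$ it increases to a set of full measure, because $2(\rho_+-\rho_-)\ge1.6z$.

This event has finite measure. Indeed, suppose that the larger of the distances from $x$ to the two sets $\Gamma$ is of order $r$. The mark at scale $cr$ requires either a density difference $0.3z$ in the copy whose interface is far, or a blue density $1.2z$ in the other copy. By \eqref{eq:cover}, \eqref{eq:pure} and Poisson domination, this has measure $O(r^{-p})$ for every $p$.

Let $\mathfrak a(x)\in\{0,1,2\}$ be the number of copies in which a red particle at $x$ is admissible. If $x$ has blue neighbours, then $\mathfrak a(x)=1$ exactly when they all belong to one copy. Let $\mathfrak a^+(x)$ be the same number after all infinite pair clusters are made positive. By GNZ, marked red particles have intensity $z\,\MM(\mathfrak a(0);0\text{ marked})$. Averaging over the finite components shows that
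\[
c_*=z\,\MM\big(\mathfrak a^+(0)-\mathfrak a(0);\ 0\text{ marked}\big)\ge0 .
\]
Equality holds only if a marked point almost never has blue neighbours in infinite pair clusters of both signs.

\medskip\noindent\textbf{Step 5: $c_*=0$.}
Choose $S=o(R)$, with $S\ge\sqrt R$, such that under $P$ and $P'$ the vertical extent of $\Gamma\cap Z$ is at most $S/4$ with probability tending to $1$. Let $W=Z\cap\{|x_d|\le R\}$. Let $W'$ and $W''$ be the concentric boxes scaled by $1/2$ and $1/4$. Let $\gamma_W$ be the coloured measure in $W$ with free boundary conditions, conditioned to have its top and bottom layers of thickness $200$ occupied.

Sample $\om$ from $P$, with the lowest cell of $\Gamma\cap Z$ at height $0$. Sample $\om'$ independently from $P'$, with its lowest cell at a uniform height in $[-S,S]$. Let $N$ be the area of the base of $W''$ divided by $2S$, so that $N\gg R^{d-2}$. For $F\in L^1(\MM)$,
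\begin{equation}\label{eq:sample}
E\int_{W''}F(\tau_x\om,\tau_x\om')\,dx=N\big(\MM(F)+o(1)\big).
\end{equation}
An event of small $P\otimes P'$-probability contributes a small multiple of $N$ to this expectation, by uniform integrability.

Keep the coloured patterns of $\om$ and $\om'$, and resample everything else from $\gamma_W$. By Lemmas~\ref{lem:factor} and~\ref{lem:mix}, this can be done without changing $W'$, except with probability $e^{-R^c}$. From now on we work with the resampled pair, and we use only the scales $r\le R/100$ to define marks. By the bound in Step 4, this changes \eqref{eq:sample} by $o(N)$ for the functions below.

\emph{Sort} the pair by making positive every pair cluster of diameter at least $\sqrt{RS}$. Let $\mathfrak M$ be the set of marked points in $W''$. Let $\mathcal X$ be $z\int_{\mathfrak M}\mathfrak a$ minus the number of red particles in $\mathfrak M$, both computed after sorting. By \eqref{eq:sample} and dominated convergence,
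\begin{equation}\label{eq:gain}
E\mathcal X=(c_*+o(1))N,\qquad E|\mathfrak M|\le CN .
\end{equation}

We now bound the law of the sorted pair on a good event. Require first that both patterns are not heavy, have $\kappa\le KR^{d-2}$, and have vertical extent at most $S/4$. A configuration exhibits at most $e^{CKR^{d-2}}$ such patterns, since each is determined by its trace. So, on this event and before sorting, the law of the pair is at most
\begin{equation}\label{eq:dens}
\exp(2\sigma R^{d-1}+CKR^{d-2})\ \gamma_W\otimes\gamma_W .
\end{equation}
The colours of the clusters that reach the wall are absorbed in the constant $C$.

Call \emph{joint chains} the chains, with steps of length $200$, of cells that are empty in either copy. Call a chain \emph{long} if its diameter is at least $\sqrt R/2$. We also require the following.
\begin{itemize}
\item[(i)] The long joint chains lie within distance $\sqrt R$ of the two patterns.
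\item[(ii)] At most $CR^{d-1}$ particles lie within distance $5$ of them.
\item[(iii)] Their union has $\kappa\le K^2R^{d-2}$.
\end{itemize}
Condition (i) fails with probability at most $e^{-R^c}$, by \eqref{eq:peierls}. So does (ii), by \eqref{eq:dens}, because this particle number has a bounded exponential moment under $\gamma_W\otimes\gamma_W$. Given the patterns and the content of $W'$, the chains attached to the patterns outside $W'$ have exponential tails. They add at most $CKR^{d-2}$ to the mean of $\kappa$, so (iii) fails with conditional probability at most $C/K$. Together with \eqref{eq:kappa} and \eqref{eq:heavy}, this gives
\begin{equation}\label{eq:bad}
E(|\mathfrak M|;\text{not good})\le(\eps_K+o(1))N,\qquad\eps_K\to0\text{ as }K\to\infty .
\end{equation}

The outer boundary of a pair cluster is followed by a joint chain. By (ii), at most $CR^{d-1}/\sqrt{RS}=o(N)$ pair clusters are involved in the sorting. So, on the good event, the law of the sorted pair satisfies \eqref{eq:dens} with an extra factor $e^{o(N)}$.

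If all cells within distance $3$ of a given cell are occupied in both copies, then this cell is still occupied in both copies after sorting. Hence each sorted copy belongs to the following event $\Psi$, which is determined outside $W'$: the bottom layer is red, the top layer is blue, and the chains of diameter at least $\sqrt R$ in $W\setminus W'$ lie in $\{|x_d|\le R/2\}$ and have $\kappa\le CK^2R^{d-2}$. On $\Psi$, some contour forms a blocking pattern with $\kappa\le CK^2R^{d-2}$. By \eqref{eq:product} and \eqref{eq:reflect},
\[
\gamma_W(\Psi)\le\exp(-\sigma R^{d-1}+CK^2R^{d-2}).
\]

Under $\gamma_W\otimes\gamma_W$, given the blue particles and the exterior of $W'$, the red particles are Poisson. So the conditional mean of $\exp(\eps\mathcal X-\eps^2z|\mathfrak M|)$ is at most $1$. Combining these estimates, the terms $\sigma R^{d-1}$ cancel and
\[
\mathrm{Prob}\big(\text{good},\ \mathcal X\ge\eps z|\mathfrak M|+\eps N\big)\le e^{o(N)-\eps^2N}.
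\]
Since $\mathcal X\le2z|\mathfrak M|$, \eqref{eq:gain} and \eqref{eq:bad} give $c_*\le C(\eps+\eps_K)$. Thus $c_*=0$.

\medskip\noindent\textbf{Step 6: proof of \eqref{eq:nocross}.}
Let $r_0\to\infty$. Almost everywhere, blue particles in infinite pair clusters of opposite signs are at distance at least $2$. By symmetry, the same holds for red particles.

Suppose that such pair clusters coexist. Extend the positive one towards the negative one by adding particles of alternating colours in small steps, deleting any finite components in the way. An addition can be blocked only by a particle of an infinite negative pair cluster. That particle would be within distance less than $2$ of the previous particle, which has the same colour. So a finite modification produces a forbidden configuration. By the DLR equations, such configurations have positive measure, a contradiction.

\medskip\noindent\textbf{Step 7: sliding.}
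Suppose that $P\ne P'$. The height that maximizes the cumulative count of red minus blue particles in a vertical unit cylinder is a covariant reference height. Hence events that depend on a vertical cylinder and are invariant under vertical shifts generate the $\sigma$-field of $P$. As $P$ and $P'$ are mutually singular, there is such an event $E$, in a cylinder $\{|x'|\le w\}$, with $P(E)\ge0.99$ and $P'(E)\le0.01$.

Let $(\tilde\om,\tilde\om')$ be obtained by flipping all infinite pair clusters. Then $(\tilde\om',\tilde\om)$ is obtained by flipping all finite components, so it has law $\MM$. For a bounded function $F$ of the pair, let $\overline F$ be the weak-$*$ limit of its averages over large horizontal balls, along a fixed ultrafilter. By the ergodic theorem applied to $E$,
\begin{equation}\label{eq:disagree}
\overline{\un\{\om\ne\tilde\om\text{ in }|x'|\le w\}}\ge0.98 .
\end{equation}

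Put
\[
h(\om)=\log\sum_{x\in\cR,\ |x'|\le w+1}e^{x_d},\qquad\Delta=h(\om)-h(\om'),\qquad\tilde\Delta=h(\tilde\om)-h(\tilde\om'),
\]
and let $m=\overline{\tanh\Delta}$. The function $m$ is unaffected by finitely many flips of finite components. By the zero-one law, it is unaffected by flipping all of them. Therefore
\begin{equation}\label{eq:2m}
\overline{\tanh\Delta-\tanh\tilde\Delta}=2m .
\end{equation}

For every $\eps>0$, the set $\{|m|\le\eps\}$ has positive measure. Indeed, $m$ is Lipschitz in the relative vertical shift of the two copies. If this set were null, the sign of $m$ would not depend on the shift. But the horizontal increments of $\Delta$, averaged over opposite directions, have a symmetric law on every invariant event of $P\otimes P'$. So the integral of $m$ over the part of such an event where $|\Delta|\le1$ is zero, a contradiction.

By \eqref{eq:nocross} and symmetry, we may assume that a part of $\{|m|\le\eps\}$ of positive measure has no infinite negative pair cluster. On this part, $\tilde\Delta\le\Delta$.

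Let $h_-(\om')$ be the lowest height of $\cB(\om')$ over $|x'|\le w+2$. Suppose that $\om\ne\tilde\om$ in $\{|x'|\le w\}$. Then a particle of $\cR(\om)$ over $|x'|\le w+1$, adjacent to $\cB(\om')$, has been removed. Hence
\[
e^{h(\om)}-e^{h(\tilde\om)}\ge e^{h_-(\om')-1}.
\]
If moreover $\Delta\le k$ and $h(\om')-h_-(\om')\le k$, then $\Delta\ge-k-1$ and $\Delta-\tilde\Delta\ge e^{-2k-1}$. So $\tanh\Delta-\tanh\tilde\Delta\ge c_k>0$.

Fix $k$ large, independently of $\eps$. The event $h(\om')-h_-(\om')>k$ has density at most $0.01$. Since $m\le\eps$, the event $\Delta>k$ has density at most $0.6$. By \eqref{eq:2m}, the density in \eqref{eq:disagree} is thus at most $0.61+2\eps/c_k$. This is a contradiction for small $\eps$, so $P=P'$.\qed

\end{document}
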